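\documentclass[11pt,oneside]{amsart}
\usepackage[hmargin=2.3cm,vmargin=2.3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Hc}{\mathbb H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\lk}{\rightsquigarrow}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dad}{dad}
\DeclareMathOperator{\coker}{coker}

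\begin{document}

\title{C*-diagonals in Kirchberg algebras arising from compact spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L05, 22A22; Secondary 46L35, 03E15}

\begin{abstract}
We determine the complexity of the conjugacy problem for Cartan subalgebras in an arbitrary UCT Kirchberg algebra $A$. To every compact metrizable space $K$ we attach, in a Borel way, a C*-diagonal of $A$ whose conjugacy class is a complete invariant for the homeomorphism type of $K$. Thus conjugacy is a complete orbit equivalence relation. Our diagonals come from untwisted principal groupoids of dynamic asymptotic dimension at most six, and they have Cantor spectrum if $K$ is totally disconnected. In particular, every UCT Kirchberg algebra has a principal ample groupoid model. Using twists, we also show that the C*-diagonals of $A$ with Cantor spectrum are not classifiable by countable structures.
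\end{abstract}

\maketitle

\section{Introduction}

The theory of Kumjian and Renault \cite{Kum86,Ren} connects C*-algebras with topological dynamics. It identifies Cartan subalgebras with twisted \'etale groupoid models, and C*-diagonals with those models whose groupoid is principal. For a UCT Kirchberg algebra, the algebra itself is determined by K-theory. It is natural to ask how much of this rigidity passes to its groupoid models.

The purpose of this paper is to show that none of it does: classifying the C*-diagonals of a single UCT Kirchberg algebra is as hard as any classification problem given by a Polish group action. The main idea is to place a compact space $K$ inside a groupoid in such a way that K-theory does not see it, while the large scale geometry of the orbits does. This requires three constructions.
\begin{itemize}
\item We enlarge an \'etale groupoid with compact unit space to a minimal one with the same K-theory, keeping control over the shape of the orbits (Proposition~\ref{prop:G}).
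\item We remove all isotropy from a groupoid carrying a suitable $\Z^m$-valued cocycle. K-theory is unchanged, the unit space is only multiplied by a Cantor space, and the result has dynamic asymptotic dimension at most $m+1$ (Theorem~\ref{thm:free}).
\item We attach to every compact metrizable space a principal model of the given algebra, from which the space can be read off (Theorem~\ref{thm:rigid}).
\end{itemize}

We say that a Cartan subalgebra of $A$ has \emph{Cantor spectrum} if its spectrum is totally disconnected and has no isolated points. The spectrum is then the Cantor space if $A$ is unital, and the non-compact locally compact Cantor space otherwise.

\begin{theorem*}[see Theorems~\ref{thm:main} and~\ref{thm:turb}]
Let $A$ be a UCT Kirchberg algebra. There is a Borel assignment $K\mapsto B_K$, from non-empty compact metrizable spaces to C*-diagonals of $A$, such that
\[
(A,B_K)\cong(A,B_{K'})\quad\Longleftrightarrow\quad K\text{ is homeomorphic to }K'.
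\]
Each $B_K$ comes from an untwisted principal groupoid of dynamic asymptotic dimension at most $6$, and $B_K$ has Cantor spectrum if $K$ is totally disconnected. Moreover, the C*-diagonals of $A$ with Cantor spectrum are not classifiable by countable structures.
\end{theorem*}

It follows that conjugacy of Cartan subalgebras of $A$, and already conjugacy of C*-diagonals, is a complete orbit equivalence relation. This is optimal, because conjugacy is induced by the Polish group $\Aut(A)$. For Cantor spectrum, conjugacy lies strictly above isomorphism of countable structures (Corollary~\ref{cor:main}).

Non-uniqueness of Cartan subalgebras in UCT Kirchberg algebras goes back to Li and Renault \cite{LR}. Chen and Li \cite{CL} constructed Cartan subalgebras $B_\Gamma$ with Cantor spectrum, indexed by the torsion-free abelian groups $\Gamma$ of finite rank which are not free abelian, such that $B_\Gamma$ determines $\Gamma$. Their invariant is isotropy, so these subalgebras are not C*-diagonals. Our theorem replaces this class of groups by arbitrary countable structures, replaces the implication by an equivalence, and produces C*-diagonals.

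That every UCT Kirchberg algebra has a C*-diagonal was proved recently by Evington and Sibbel \cite{ES3,ES4} and by Oyetunbi and Yang \cite{OY}. Their constructions use a minimal homeomorphism of an infinite compact space with the K-theory of a point, and do not give totally disconnected spectra. Diagonals with Cantor spectrum were available for special classes, see for instance \cite{BCSS,SW,ES1}. These include $\cO_k$ for finite $k$, and infinitely many non-conjugate ones in $\cO_2$ are exhibited in \cite{ES2}. To our knowledge, their existence was open for $\cO_\infty$. Large families of diagonals in stably finite algebras are constructed in \cite{Li22}, and non-classification results for Cartan subalgebras of II$_1$ factors are proved in \cite{SV,Spa}.

Several ingredients are borrowed. Section~\ref{s:G} is a groupoid version of a construction of Kumjian \cite{Kum04}; related groupoid models appear in \cite{BCSS,Mey}. The idea of removing isotropy by letting a cocycle drive an auxiliary system comes from \cite{BCSS,SW,ES1}. We replace that system by pairs of Rokhlin towers of heights $k$ and $k+1$ inside $\cO_\infty$, and pass to a limit using the machinery of \cite{BL,Li20}.

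\begin{remark*}
An ample groupoid is determined by its countable inverse semigroup of compact open bisections, so the last assertion of the theorem is a phenomenon of twists. We do not determine the exact complexity of conjugacy for Cantor spectrum when arbitrary twists are allowed. Nor do we claim that the constant $6$ is optimal.
\end{remark*}

\section{Preliminaries}

We write $\N=\{0,1,\dotsc\}$, and $|\cdot|$ is the maximum norm on $\Z^d$. We use the Kirchberg--Phillips theorem in the following form (see \cite{Ror}). Unital UCT Kirchberg algebras are classified by $(K_0,[1],K_1)$. Non-unital ones are stabilizations of unital ones and are classified by $(K_0,K_1)$.

\subsection{Groupoids and links}

Groupoids are second countable, locally compact, Hausdorff and \'etale, except for reductions $G|_V$ to arbitrary sets of units, which just carry the subspace topology. We put $G_x=s^{-1}(x)$, and $\cR_I$ is the full equivalence relation on a countable set $I$. A \emph{cocycle} is a continuous homomorphism to an abelian group. An example is $\delta f=f\circ r-f\circ s$ for a continuous function $f$ on $G^{(0)}$. All $2$-cocycles are continuous, normalized and $\T$-valued. A $2$-cocycle is a \emph{coboundary} if it has the form $\beta(g)\beta(h)\overline{\beta(gh)}$ with $\beta$ continuous.

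If $G$ is principal, then $C_0(G^{(0)})$ is a C*-diagonal in $C^*_r(G,\sigma)$. The pairs attached in this way to $(G,\sigma)$ and $(G',\sigma')$ are isomorphic if and only if there is an isomorphism $\Phi\colon G\to G'$ such that $\sigma'\circ\Phi$ is cohomologous to $\sigma$ \cite{Kum86,Ren}. Following \cite{GWY}, $\dad(G)\le d$ means that for every compact $C\subseteq G$ there is an open cover $U_0,\dotsc,U_d$ of $G^{(0)}$ such that each $C\cap G|_{U_i}$ generates a relatively compact subgroupoid.

A \emph{link} $G\lk G'$ consists of an open subgroupoid $H\subseteq G'$ containing $G'^{(0)}$ and a continuous, proper, surjective homomorphism $p\colon H\to G$ which maps every $H_x$ bijectively onto $G_{p(x)}$. Links can be composed, and multiplied by a fixed groupoid. If $\sigma'|_H=\sigma\circ p$, then $f\mapsto f\circ p$ defines an embedding $C^*_r(G,\sigma)\to C^*_r(G',\sigma')$.

Let $(H_n,p_n)\colon G_n\lk G_{n+1}$, $n\in\N$, be links. Let $\wt G_n$ be the groupoid of all sequences $(g_j)_{j\ge n}$ with $g_j\in G_j$, $g_{j+1}\in H_j$ and $p_j(g_{j+1})=g_j$, in the product topology. Dropping the first entry identifies $\wt G_n$ with an open subgroupoid of $\wt G_{n+1}$. The \emph{limit} $\wt G=\bigcup_n\wt G_n$ has unit space $\varprojlim G_n^{(0)}$, and the projections $\pi_n\colon\wt G_n\to G_n$ are links $G_n\lk\wt G$. For compatible $2$-cocycles they induce
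\begin{equation}\label{e:limit}
C^*_r(\wt G,\sigma)\cong\varinjlim C^*_r(G_n,\sigma),\qquad C_0(\wt G^{(0)})\cong\varinjlim C_0(G_n^{(0)}).
\end{equation}
These facts are taken from \cite{BL} and \cite[\S~5]{Li20}.

\subsection{Admissible cocycles}\label{ss:adm}

\begin{definition}
A cocycle $c\colon G\to\Z^m$ is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] If $r(g)=s(g)$ and $c(g)=0$, then $g$ is a unit.
\item[(A2)] For every compact $C\subseteq G$ and every $R$, the products $g_j\dotsm g_1$ of elements of $C$ with $|c(g_i\dotsm g_1)|\le R$ for all $i\le j$ form a relatively compact set.
\end{enumerate}
\end{definition}

Admissibility passes to products, finite disjoint unions and reductions to compact open sets. It is unaffected by adding $\delta f$ with $f$ bounded. Proper cocycles satisfy (A2), and the zero cocycle is admissible on a space and on $\cR_I$. If (A2) holds for a compact set $C$ and all $R$, then it holds for all subsets of powers of $C$.

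The length cocycle $(x,n,y)\mapsto n$ on the groupoid of a row-finite graph without sinks is admissible. Indeed, (A1) is clear. Let $T$ be the shift, and choose $M$ such that every $(x,n,y)\in C$ satisfies $T^ax=T^by$ for some $a,b\le M$ with $a-b=n$. By induction on $j$, every product $(x,n,y)$ as in (A2) satisfies $T^{M+R+n}x=T^{M+R}y$. Together with $x\in r(C)$, $y\in s(C)$ and $|n|\le R$, this defines a compact set.

For a compact set $C\subseteq G$, join $\gamma$ to $g\gamma$ whenever $g\in C\cup C^{-1}$. Let $\Gamma(C,x)$ be the connected component of $x$ in the resulting graph on $G_x$. Call a Lipschitz map from a connected graph to $\Z^d$ \emph{light} if, for every $R$, the connected subgraphs whose image has diameter at most $R$ have uniformly bounded cardinality. A compact set meets all source fibres in boundedly many points, so an admissible cocycle is light on every $\Gamma(C,x)$. Products of light maps are light, where products of graphs carry the maximum metric.

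We will use the following standard colouring twice. Fix $R\ge1$ and a modulus $k\ge(d+1)R$. For $0\le i\le d$, the \emph{$i$-th wall} consists of the residues of $iR,\dotsc,(i+1)R-1$. The walls are disjoint, so for any $d$ residues, possibly with different moduli, there is an $i$ such that none of them lies in the $i$-th wall. A sequence of integers with steps of size at most $R$ which avoids the $i$-th wall modulo $k$ stays in an interval of length $k$.

\begin{lemma}\label{lem:hex}
If a graph $\Gamma$ admits a light map $\varphi$ to $\Z^4$, then there is no injective Lipschitz map $\psi\colon\N^5\to\Gamma$.
\end{lemma}

\begin{proof}
Suppose that $\psi$ exists, and let $R\ge1$ be an integer Lipschitz constant for $\varphi\psi$. Colour $v\in\N^5$ by some $i\in\{0,\dotsc,4\}$ such that no coordinate of $\varphi\psi(v)$ lies in the $i$-th wall modulo $5R$. By the Hex theorem \cite{Gale}, every colouring of $\{1,\dotsc,n\}^5$ with five colours has a monochromatic path, with steps of norm one, joining two opposite faces. Along this path, $\varphi\psi$ has diameter at most $5R$. Join the $\psi$-images of consecutive points by geodesics. This gives a connected subgraph of $\Gamma$ with at least $n$ vertices, whose image under $\varphi$ has diameter bounded independently of $n$. This contradicts lightness.
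\end{proof}

\subsection{Borel reducibility}

The closed subsets of a separable C*-algebra $A$ form a standard Borel space for the Effros Borel structure, and the Polish group $\Aut(A)$ acts on it in a Borel way. Sets of Cartan subalgebras carry the relative Borel structure. Conjugacy, that is $(A,B)\cong(A,B')$, is the restriction of the orbit equivalence relation. Compact metrizable spaces are parametrized by the Polish space of non-empty compact subsets of the Hilbert cube $\Hc$. We need three known results.
\begin{itemize}
\item Homeomorphism of compact subsets of $\Hc$ is a \emph{complete orbit equivalence relation}: it is Borel reducible to the orbit relation of a Borel action of a Polish group, and every such orbit relation is Borel reducible to it \cite{Zie}.
\item Isomorphism of countable structures, in any countable language, is Borel reducible to homeomorphism of compact subsets of the Cantor space \cite{CG}.
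\item The translation action of $c_0$ on $\R^\N$ is turbulent. Hence a Borel map from $\R^\N$ to countable structures which sends each $c_0$-coset into one isomorphism class sends a comeagre set into one isomorphism class \cite[Chapter~3]{Hjo}.
\end{itemize}

The next lemma makes the isomorphisms supplied by classification depend on parameters in a Borel way. Polynomials are $*$-polynomials over $\mathbb Q+i\mathbb Q$ without constant term.

\begin{lemma}\label{lem:borel}
For $t$ in a standard Borel space, let $A_t\cong A$ be generated by a sequence $a(t)=(a_i(t))_i$, and let $B_t$ be generated by the $a_i(t)$ with $i$ in a fixed set of indices. Suppose that $t\mapsto\|P(a(t))\|$ is Borel for every polynomial $P$. Then there are isomorphisms $\varphi_t\colon A_t\to A$ such that $t\mapsto\varphi_t(B_t)$ is Borel.
\end{lemma}

\begin{proof}
The generating sequences form a $G_\delta$ subset $\mathcal D$ of $A^\N$. Let $\mathcal S_t$ be the set of all $y\in\mathcal D$ with $\|P(y)\|=\|P(a(t))\|$ for all $P$. It is closed in $\mathcal D$ and consists of the images of $a(t)$ under isomorphisms $A_t\to A$, so it is a single $\Aut(A)$-orbit. The set $\{(t,y):y\in\mathcal S_t\}$ is Borel.

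Let $(\alpha_k)$ be dense in $\Aut(A)$ and let $U\subseteq\mathcal D$ be open. The condition $\mathcal S_t\cap U\ne\emptyset$ is analytic in $t$. It is also coanalytic, since it says that every $y\in\mathcal S_t$ satisfies $\alpha_k(y)\in U$ for some $k$. So it is Borel. The Kuratowski--Ryll-Nardzewski theorem \cite[12.13]{Kec} gives a Borel choice $y(t)\in\mathcal S_t$, which defines $\varphi_t$. Then $\varphi_t(B_t)$ is the closure of a sequence depending on $t$ in a Borel way.
\end{proof}

\section{Minimal groupoids with prescribed K-theory}\label{s:G}

In this section, $W$ is a groupoid with compact unit space $Y$, and $Q\subseteq Y$ is countable and dense. Put
\[
N=\{(h,i)\in W\times\N: s(h)\in Q\},\qquad N_0=Q\times\N,\qquad \rho(h,i)=r(h).
\]
Then $W$ acts freely on $N$ by $g(h,i)=(gh,i)$, and each orbit contains exactly one element of $N_0$. We view $N$ as an alphabet. Let $X$ consist of all infinite words in $N$ and all \emph{finite elements} $wy$, where $w$ is a finite, possibly empty, word and $y\in Y$. Define $\rho\colon X\to Y$ by $\rho(y)=y$ and $\rho(nx)=\rho(n)$.

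For a finite word $w$ and $f\in C(Y)$, put $f_w(wx)=f(\rho(x))$, and $f_w=0$ outside $wX$. Give $X$ the weakest topology in which all $f_w$ are continuous. These functions separate points, so $X$ is metrizable. To see that $X$ is compact, identify $Y^+=Y\sqcup N$ with the closed set $(Y\times\{\infty\})\cup\{(\rho(n),n):n\in N\}$ in $Y\times(N\cup\{\infty\})$. Truncating a sequence after its first entry in $Y$ is a continuous surjection $(Y^+)^\N\to X$.

The sets $wX$ are clopen. A neighbourhood basis at $y\in Y$ is given by the sets $\rho^{-1}(V)\setminus\bigcup_{n\in F}nX$, with $V\ni y$ open and $F\subseteq N$ finite. Hence both $X\setminus Y$ and the set of finite elements are dense. Every infinite word and every set $wY$ is an intersection of clopen sets. So $X$ is totally disconnected if $Y$ is.

The groupoid $W$ acts on $X$, with anchor $\rho$, by $g\cdot s(g)=r(g)$ and $g(nx)=(gn)x$. For an open bisection $U\subseteq W$ this gives a homeomorphism $\alpha_U\colon\rho^{-1}(s(U))\to\rho^{-1}(r(U))$. We also have homeomorphisms $\lambda_w\colon X\to wX$, $x\mapsto wx$. Note that $\alpha_U\lambda_n=\lambda_{gn}$ if $g\in U$ has source $\rho(n)$, and that $\alpha_U\lambda_n$ is empty if there is no such $g$. So the maps $\lambda_v\alpha_U\lambda_w^{-1}$ are closed under products and inverses.

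Let $\cG=\cG(W,Q)$ be the groupoid of germs of these maps. The map $\lambda_v\alpha_U\lambda_w^{-1}$ changes the length of finite elements by $|v|-|w|$. As finite elements are dense, this number defines a cocycle $\ell\colon\cG\to\Z$. Germs of the maps $\alpha_U$ are called \emph{horizontal arrows}. Germs of $\lambda_q$ with $q\in N_0$ are \emph{up arrows}, and their inverses are \emph{down arrows}; both are called \emph{vertical}. These arrows generate $\cG$.

\begin{proposition}\label{prop:G}
\begin{enumerate}
\item[(i)] $\cG$ is Hausdorff. The horizontal arrows form an open subgroupoid isomorphic to $W\ltimes X$, and $(g,x)\mapsto g$ is a link $W\lk\cG$.
\item[(ii)] Every cocycle $a$ on $W$ has a unique extension to $\cG$, again denoted by $a$, which equals $a(g)$ on $(g,x)$ and vanishes on up arrows. A $2$-cocycle on $\cG$ is a coboundary if its restriction to $W\ltimes X$ is.
\item[(iii)] If $c\colon W\to\Z^m$ is admissible, then so is $(c,\ell)\colon\cG\to\Z^{m+1}$.
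\item[(iv)] Let $a,a'$ be real-valued cocycles on $W$, and put $\sigma(g,h)=\exp(ia(g)a'(h))$ on $W$ and on $\cG$. If $C^*_r(W,\sigma)$ is nuclear and satisfies the UCT, then $C^*_r(\cG,\sigma)$ is a unital UCT Kirchberg algebra with the same invariant $(K_0,[1],K_1)$.
\end{enumerate}
\end{proposition}

For a compact symmetric set $D\subseteq W$ containing $Y$ and a finite set $F\subseteq N_0$, let $C(D,F)$ consist of the horizontal arrows over $D$ and the germs of $\lambda_q^{\pm1}$, $q\in F$. This set is compact, and every compact subset of $\cG$ lies in a power of some $C(D,F)$.

\begin{lemma}\label{lem:updown}
Suppose that an up arrow is followed by a horizontal arrow and then by a down arrow. Then the horizontal arrow is a unit and the other two are mutually inverse. In particular, a path without repeated vertices in $\Gamma(C(D,F),x)$ takes all its down steps before all its up steps.
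\end{lemma}

\begin{proof}
If $(gq)x\in q'X$ with $q,q'\in N_0$, then $gq=q'$. Hence $q=q'$, and $g$ is a unit by freeness.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:G}]
(i) If $v\ne w$, then $\lambda_v\alpha_U\lambda_w^{-1}$ has no trivial germs: either $\ell\ne0$, or there are no fixed points. Now consider the germ of $\alpha_U$ at $x$, and let $g\in U$ have source $\rho(x)$. If $g$ is a unit, the germ is trivial. Otherwise it is not, because $U\setminus Y$ is open and $W$ acts freely on the dense set $X\setminus Y$. Thus the units form a clopen subset of each basic bisection, so $\cG$ is Hausdorff. The same computation shows that $W\ltimes X\to\cG$ is injective. The map $(g,x)\mapsto g$ is a link since $X$ is compact and $\rho$ is onto.

(ii) Let $\psi$ be a continuous homomorphism from $W\ltimes X$ to a topological groupoid. Extend it continuously to the up arrows, compatibly with sources and ranges, and to the down arrows by inversion. We claim that $\psi$ extends to a homomorphism on $\cG$. It suffices to see that a word in the generators whose product is a unit is sent to a unit. This is clear if there is no vertical arrow. Otherwise, since the total value of $\ell$ is zero, some cyclic permutation of the word contains an up arrow followed by horizontal arrows and a down arrow. By Lemma~\ref{lem:updown} this subword can be deleted, and induction applies. The extension is continuous because $\cG$ is covered by products of open bisections consisting of generators.

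The first assertion follows at once. For the second, apply the claim to a continuous homomorphic section, over $W\ltimes X$, of the central extension $\cG\times\T$ defined by the $2$-cocycle. On up arrows use $g\mapsto(g,1)$.

(iii) An isotropy arrow with $\ell=0$ is a germ of some $\lambda_w\alpha_U\lambda_w^{-1}$, so it is conjugate to a horizontal arrow $(g,x)$ with $gx=x$. If $x\notin Y$, then $g$ is a unit by freeness. If $x\in Y$ and $c(g)=0$, then $g$ is a unit by (A1) for $W$. This proves (A1).

For (A2), take a path in $\Gamma(C(D,F),x)$, starting at $x$, along which $|(c,\ell)|\le R$, where $R$ is an integer. Erase its loops. By Lemma~\ref{lem:updown}, at most $3R$ vertical steps remain. Along each horizontal segment, $c$ differs from its initial value by at most $2R$. By (A2) for $W$, the product of the segment lies over a compact set $D'$ depending only on $D$ and $R$. So the path ends in $C(D',F)^{6R+1}$.

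(iv) We use the following result of Kumjian \cite[Theorems~2.8 and~3.1]{Kum04}, which builds on \cite{Pim}. Let $B$ be a separable, unital, nuclear C*-algebra satisfying the UCT, represented unitally and faithfully on a separable Hilbert space $\mathfrak H$ so that no non-zero element acts compactly. Then the Toeplitz--Pimsner algebra $\mathcal T$ of the correspondence $\mathfrak H\otimes B$ is a unital UCT Kirchberg algebra, and $B\to\mathcal T$ is a KK-equivalence.

Take $B=C^*_r(W,\sigma)$ and $\mathfrak H=\ell^2(N)$, with the direct sum of the regular representations at the points of $Q$, each with infinite multiplicity. This representation is faithful since $Q$ is dense. By (i), $B$ embeds unitally into $C^*_r(\cG,\sigma)$. Let $S_n$ be the characteristic function of the set of germs of $\lambda_n$. The $S_n$ are isometries with orthogonal ranges. For $n=(h,i)$, the cocycle $a'$ has the constant value $a'(h)$ on the germs of $\lambda_n$. Therefore
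\[
bS_n=\sum_{g\in W_{\rho(n)}}b(g)\,\sigma(g,h)\,S_{gn}\qquad(b\in C_c(W)).
\]
So $\delta_n\otimes b\mapsto S_nb$ is a Toeplitz representation, and we get a unital homomorphism $\mathcal T\to C^*_r(\cG,\sigma)$. Its image contains all $f_w=S_wfS_w^*$, hence $C(X)$. It also contains all $S_vbS_w^*$, hence every compactly supported continuous function on a basic bisection. So it is surjective, and it is injective because $\mathcal T$ is simple.
\end{proof}

If $W$ is a point, then $N=\N$ and we obtain the usual minimal groupoid model $\cG_\infty$ of $\cO_\infty$. Its unit space is the Cantor space $\Omega$ of finite and infinite words in $\N$. Its arrows are determined by range, length and source, and $\ell$ is admissible.

\section{Removing isotropy}

\begin{theorem}\label{thm:free}
Let $m\ge0$. There are a groupoid $L$, whose unit space $\wt\Omega$ is a Cantor space, and a cocycle $c_L\colon L\to\Z^m$ with the following properties. For any groupoid $G$ with an admissible cocycle $c\colon G\to\Z^m$, put
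\[
\wt G=\{(g,l)\in G\times L: c(g)=c_L(l)\}.
\]
\begin{enumerate}
\item[(i)] $\wt G$ is an increasing union of open subgroupoids $\wt G_n$, with links $\pi_n\colon\wt G_n\to G\times\cG_\infty$ of the form $(g,l)\mapsto(g,\pi_n(l))$. For $g\in G$ and $\omega\in\wt\Omega$, the set $\{r(l):(g,l)\in\wt G,\ s(l)=\omega\}$ is dense in $\wt\Omega$.
\item[(ii)] $\wt G$ is principal and $\dad(\wt G)\le m+1$.
\item[(iii)] Let $\sigma$ be a $2$-cocycle on $G$, pulled back to $\wt G$. If $B=C^*_r(G,\sigma)$ is simple, nuclear and satisfies the UCT, then $C^*_r(\wt G,\sigma)\cong B\otimes\cO_\infty$.
\end{enumerate}
\end{theorem}

The case where $G$ is a point already gives a C*-diagonal with Cantor spectrum in $\cO_\infty$. For the proof, let $\cE_k=\cR_{\Z/k}\sqcup\cR_{\Z/(k+1)}$. The following lemma is a groupoid form of a unital embedding $\cO_\infty\otimes(M_k\oplus M_{k+1})\to\cO_\infty$.

\begin{lemma}\label{lem:towers}
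For all $k,d\ge1$ there is a link $(H,p)\colon\cG_\infty\times\cE_k^d\lk\cG_\infty$ such that $\ell\circ\mathrm{pr}_1\circ p=\ell+\delta f$ on $H$ for some $f\in C(\Omega,\Z)$.
\end{lemma}

\begin{proof}
By iteration, we may assume $d=1$. Let $[V]$ denote the class of a clopen set $V$ in the type semigroup of $\cG_\infty$, and put $V_i=\Omega\setminus\bigcup_{j<i}j\Omega$. Then $[V_i]=[V_{i+1}]+[\Omega]$, so
\[
[V_{i+1}]+[V_2]=[V_{i+3}]+2[\Omega]+[V_2]=[V_{i+3}]+[\Omega]=[V_{i+2}].
\]
Hence $[V_{k+1}]=k[V_2]$ and $[\Omega]=k[V_2]+(k+1)[V_0]$. So there are compact open bisections $T_e$, $e\in\cE_k^{(0)}$, whose ranges partition $\Omega$, with source $V_2$ for $e\in\Z/k$ and source $V_0$ for $e\in\Z/(k+1)$.

Let $V$ be $V_0$ or $V_2$. The maps $\lambda'_i=\lambda_{i+2}|_V$, $i\in\N$, send $V$ onto disjoint clopen subsets of $V$ which miss the empty word. For $x\in V$, let $\varphi(x)\in\Omega$ be the longest word such that $x\in\lambda'_w(V)$ for all its finite prefixes $w$. Then $\varphi^{-1}(w\Omega)=\lambda'_w(V)$. So $\varphi$ is continuous. Its image contains all finite words, so $\varphi$ is onto.

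The germs of the maps $\lambda'_v(\lambda'_w)^{-1}$ form an open subgroupoid $H_V$ of $\cG_\infty|_V$. Define $p_V\colon H_V\to\cG_\infty$ by $(x',n,x)\mapsto(\varphi(x'),n,\varphi(x))$. The preimage of the bisection $\lambda_v\lambda_w^{-1}$ is exactly the bisection $\lambda'_v(\lambda'_w)^{-1}$, whose source is $\varphi^{-1}(w\Omega)$. Hence $p_V$ is a link, and it preserves $\ell$.

Now let $H$ consist of all $T_{e'}gT_e^{-1}$ with $(e',e)\in\cE_k$ and $g\in H_{s(T_e)}$. Let $p$ send this arrow to $(p_{s(T_e)}(g),(e',e))$. This is a link. We can take for $f(x)$ minus the length of the arrow in $\bigcup_eT_e$ with range $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Put $d=m+1$ and $G_n=G\times\cG_\infty$. We define recursively cocycles $\ell_n=\ell+\delta f_n$ on $\cG_\infty$, with $f_n\in C(\Omega,\Z)$ and $f_0=0$, and links $G_n\lk G_{n+1}$. The cocycle $b_n=(c,\ell_n)\colon G_n\to\Z^d$ is admissible. The group $\Z^d$ acts coordinatewise on the units of $\cE_{n+1}^d$ by translation. The open subgroupoid
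\begin{equation}\label{e:graph}
\{(g,(e+b_n(g),e)):g\in G_n,\ e\text{ a unit}\}\subseteq G_n\times\cE_{n+1}^d
\end{equation}
and the projection to $G_n$ form a link. Compose it with the link $G\times\cG_\infty\times\cE_{n+1}^d\lk G\times\cG_\infty$ from Lemma~\ref{lem:towers} to get $(H_n,p_n)\colon G_n\lk G_{n+1}$. By that lemma we can choose $f_{n+1}$, independently of $G$, such that $b_{n+1}=b_n\circ p_n$ on $H_n$.

Let $\wt G$ be the limit. Let $L$ be the limit in the special case $G=\Z^m$, $c=\id$, and let $c_L$ be its first coordinate. The links do not change the $G$-coordinate $g$, and they involve it only through $c(g)$. So $\wt G$ is the fibre product in the statement. The space $\wt\Omega$ is an inverse limit of copies of $\Omega$ under surjections, hence a Cantor space.

(i) Only the density remains to be checked. A non-empty open subset of $\wt\Omega$ contains $\pi_n^{-1}(U)$ for some $n$ and some non-empty open $U\subseteq\Omega$. By minimality, some $g'\in\cG_\infty$ leads from $\pi_n(\omega)$ into $U$. Now lift $(g,g')$ to $\wt G_n$.

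(ii) The $b_n$ define a cocycle $b\colon\wt G\to\Z^d$. By \eqref{e:graph}, there are continuous maps $e_n$ from $\wt G^{(0)}$ to the units of $\cE_{n+1}^d$ such that
\[
e_n(r(g))=e_n(s(g))+b(g)\qquad(g\in\wt G_n).
\]
Let $g$ be an isotropy arrow. For all large $n$, each coordinate of $b(g)$ is divisible by $n+1$ or by $n+2$. So $b(g)=0$, and $\pi_n(g)$ is a unit by (A1). Since $\pi_n$ is injective on source fibres, $g$ is a unit.

Let $C\subseteq\wt G$ be compact and symmetric, with $|b|\le R$ on $C$. Choose $n\ge(d+1)R$ with $C\subseteq\wt G_n$. For $0\le i\le d$, let $U_i$ be the set of units $x$ such that no coordinate of $e_n(x)$ lies in the $i$-th wall. These clopen sets cover $\wt G^{(0)}$. Along any product of elements of $C\cap\wt G|_{U_i}$ we have $|b|\le n+2$. By (A2) for $b_n$ and properness of $\pi_n$, these products form a relatively compact set. Thus $\dad(\wt G)\le d$.

(iii) By \eqref{e:limit}, $C^*_r(\wt G,\sigma)=\varinjlim(B\otimes\cO_\infty,\varphi_n)$. Let $j_n\colon\cO_\infty\otimes C^*(\cE_{n+1}^d)\to\cO_\infty$ be the unital embedding from Lemma~\ref{lem:towers}. Let $u_1,\dotsc,u_d\in C^*(\cE_{n+1}^d)$ be the commuting unitaries implementing the translations. Then
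\begin{equation}\label{e:phi}
\varphi_n(x)=(\id_B\otimes j_n)(x\otimes u_1^{t_1}\dotsm u_d^{t_d})\qquad\text{for $x$ supported in }b_n^{-1}(t).
\end{equation}
The same formula defines a homomorphism for any commuting unitaries $u_i$, depending continuously on them. Indeed, it factors through the homomorphism $B\otimes\cO_\infty\to B\otimes\cO_\infty\otimes C(\T^d)$ given by the torus action associated with $b_n$. Each $u_i$ has finite spectrum, so it is connected to $1$ by unitaries in $C^*(u_i)$. Hence $\varphi_n$ is homotopic to $\id_B\otimes j_n(\,\cdot\,\otimes1)$.

The latter map fixes $B\otimes1$, and $B\to B\otimes\cO_\infty$ is an isomorphism on K-theory. So $\varphi_n$ induces the identity on K-theory. As an inductive limit of UCT Kirchberg algebras, $C^*_r(\wt G,\sigma)$ is a UCT Kirchberg algebra. It is unital exactly when $B$ is, and then the $\varphi_n$ are unital. The Kirchberg--Phillips theorem completes the proof.
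\end{proof}

\section{Groupoids attached to compact spaces}\label{s:K}

From now on, $A$ is a UCT Kirchberg algebra. Write $A\cong A_0\otimes C^*(\cR_I)$, where $A_0$ is a unital UCT Kirchberg algebra and $I$ is $\{0\}$ or $\N$.

\begin{theorem}\label{thm:rigid}
For every non-empty compact set $K\subseteq\Hc$, the groupoid $\wt G_K$ constructed below is principal, with $\dad(\wt G_K)\le6$ and $C^*_r(\wt G_K)\cong A$. Its unit space has no isolated points, and is totally disconnected if $K$ is. Moreover, $\wt G_K\cong\wt G_{K'}$ if and only if $K$ and $K'$ are homeomorphic.
\end{theorem}

\subsection{The construction}

We need three building blocks. The first one carries the K-theory. It rests on a result of Szyma\'nski \cite{Szy}, for which we include a short proof.

\begin{lemma}
Let $M$ be an endomorphism of the free abelian group with basis $(e_i)_{i\in\N}$. There is a groupoid $\cP$, with compact totally disconnected unit space and an admissible $\Z$-valued cocycle, such that $C^*_r(\cP)$ is nuclear, satisfies the UCT and has invariant $(\coker M,[e_0],\ker M)$.
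\end{lemma}

\begin{proof}
Write $M=M^+-M^-$, with column-finite matrices over $\N$ whose $(i,j)$ entries are positive for $|i-j|\le1$. Consider the graph with vertices $u_i,v_i$ and the following edges. From $u_i$ there are two loops and one edge to $v_i$. From $v_j$ there is one loop and, in addition, there are $M^+_{ij}$ edges to $u_i$ and $M^-_{ij}$ edges to $v_i$. This graph is row-finite and strongly connected. By \cite{RS}, the K-groups of its C*-algebra are the cokernel and kernel of
\[
u_i\mapsto u_i+v_i,\qquad v_j\mapsto\sum_i(M^+_{ij}u_i+M^-_{ij}v_i).
\]
Eliminating $v_i=-u_i$ identifies them with $\coker M$ and $\ker M$. Let $\cP$ be the reduction of the graph groupoid to the paths starting at $u_0$. It corresponds to a full corner.
\end{proof}

Using free resolutions and the backward shift, we obtain such groupoids $\cP_0$, $\cP_1$, $\cP_2$ with
\[
(K_0,[1],K_1)=(K_0(A_0),[1],0),\qquad (K_0,K_1)=(K_1(A_0),0),\qquad (K_0,K_1)=(0,\Z),
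\]
respectively. By the K\"unneth formula, $W_A=\cP_0\sqcup(\cP_1\times\cP_2)$ has the same invariant as $A_0$.

The second block is a compactified sequence of cubes. Let
\[
Y_\square=\{(\xi_i,\eta_i)_{i=1}^3\in(\N\cup\{\infty\})^6:\ \xi_1+\eta_1=\xi_2+\eta_2=\xi_3+\eta_3\}.
\]
Let $t\in\Z^3$ act partially on this compact space by $(\xi_i,\eta_i)\mapsto(\xi_i+t_i,\eta_i-t_i)$, wherever all entries stay non-negative. The transformation groupoid $W_\square$ is amenable. The cocycle $t\colon W_\square\to\Z^3$ is proper and injective on source fibres, hence admissible.

The points where the common sum is a given finite number are isolated and form one finite orbit without isotropy. The union of these orbits is dense. Its complement $Z_\square$ is closed and invariant. At $z\in Z_\square$ we have $\xi_i=\infty$ or $\eta_i=\infty$ for each $i$, so all translations in some orthant of $\Z^3$ are defined at $z$. Moving along the diagonal of this orthant, we see that the orbit of $z$ accumulates at $z_\infty=(\infty,\dotsc,\infty)$.

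The third block is a thickening of $K$. By the Kuratowski--Ryll-Nardzewski theorem, choose points $k_j\in K$, $j\in\N$, depending on $K$ in a Borel way, such that every point of $K$ is a cluster point of $(k_j)$. Put
\[
\wh K=(K\times\{0\})\cup\{(k_j,2^{-j}):j\in\N\}\subseteq\Hc\times[0,1].
\]
The isolated points of $\wh K$ are dense, and $K$ is the set of non-isolated points. So $\wh K$ determines $K$. Conversely, every homeomorphism $h\colon K\to K'$ extends to a homeomorphism $\wh K\to\wh K'$ (compare \cite{Pel}). Indeed, match the indices back and forth, pairing the least unmatched index on one side at step $n$ with an unmatched index on the other side, so that the points $h(k_j)$ and $k'_{j'}$ have distance less than $1/n$.

Let $\cG_2$ be the groupoid of the graph with one vertex and two loops. It is minimal, with unit space $Y_2=\{0,1\}^\N$, and $C^*_r(\cG_2)=\cO_2$. Define
\[
W_K=W_A\sqcup(\wh K\times W_\square\times\cG_2),\qquad Z=\wh K\times Z_\square\times Y_2\subseteq Y=W_K^{(0)}.
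\]
Fix countable dense sets $Q_A\subseteq W_A^{(0)}$ and $Q_2\subseteq Y_2$, and put
\[
Q=Q_A\sqcup\big((\wh K\setminus K)\times(Y_\square\setminus Z_\square)\times Q_2\big).
\]
Define an admissible cocycle $c\colon W_K\to\Z^4$ from the length cocycles and $t$ as follows:
\[
(\ell,0,0,0)\text{ on }\cP_0,\qquad(\ell_{\cP_1},\ell_{\cP_2},0,0)\text{ on }\cP_1\times\cP_2,\qquad(\ell_{\cG_2},t_1,t_2,t_3)\text{ on }\wh K\times W_\square\times\cG_2.
\]
Write $c=(c',c'')$ with $c',c''$ taking values in $\Z^2$. The set $Z$ is closed, invariant and disjoint from $Q$. For $y\in Y\setminus Z$,
\begin{equation}\label{e:small}
\text{$c''$ is bounded on $(W_K)_y$, and the closure of the orbit of $y$ misses $Z$.}
\end{equation}
Let $\cG_K=\cG(W_K,Q)$, with unit space $X$. Finally, let $\wt G_K$ be obtained by applying Theorem~\ref{thm:free} to $\cG_K\times\cR_I$ and the admissible cocycle $(c,\ell)$, which takes values in $\Z^5$. Its unit space is $X\times I\times\wt\Omega$.

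\subsection{Recovering the space}

For a compact subset $C$ of a groupoid, let $\Lambda(C)$ be the set of units $x$ for which there is an injective Lipschitz map $\N^5\to\Gamma(C,x)$. This set increases with $C$, and its definition only refers to the topological groupoid.

For a finite set $F\subseteq N_0$, let $X_F\subseteq X$ consist of all $wz$ with $z\in Z$ and $w$ a finite word in the letters from $W_KF$. Put
\[
\wt Z=Z\times\{0\}\times\wt\Omega,\qquad\wt X_F=X_F\times I\times\wt\Omega.
\]
On the union of the $\wt X_F$, define $\kappa(wz,i,\omega)\in\wh K$ to be the $\wh K$-coordinate of $z$. The map $\kappa$ is constant on orbits.

\begin{lemma}\label{lem:open}
The sets $wZ$ contained in $X_F$ are open in $X_F$. Hence $\kappa$ is continuous on $\wt X_F$.
\end{lemma}

\begin{proof}
By \eqref{e:small}, the complement $V$ of the closure of $\rho(W_KF)$ is an open neighbourhood of $Z$ in $Y$. We have $wZ=X_F\cap w\rho^{-1}(V)$.
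\end{proof}

\begin{lemma}\label{lem:light}
If $x\in X\setminus X_F$, then $(c',\ell)\colon\Gamma(C(D,F),x)\to\Z^3$ is light for every $D$.
\end{lemma}

\begin{proof}
Delete the vertical edges, and call the remaining components \emph{pieces}. The piece of $\gamma$ consists of arrows $g\gamma$ with $g\in W_K$ and $s(g)=\rho(r(\gamma))$. If a down edge starts at $\gamma$, then $\rho(r(\gamma))\in\rho(F)$. As $F$ is finite, \eqref{e:small} gives a common bound for the variation of $c''$ on all pieces from which a down edge starts.

By Lemma~\ref{lem:updown}, there is at most one other piece. Let $\gamma$ lie in it. The set $X_F$ is invariant under $C(D,F)$ and does not contain $x$, so $r(\gamma)\notin Z$. Since $\rho(N)$ misses $Z$, also $\rho(r(\gamma))\notin Z$. So $c''$ is bounded on this piece too. Thus there is $M$ such that $c''$ varies by at most $M$ on every piece.

Let $\Delta$ be a connected subgraph on which $(c',\ell)$ has diameter at most $R$. By Lemma~\ref{lem:updown}, any two vertices of $\Delta$ are joined in $\Delta$ by a path with at most $2R$ vertical steps. As $c$ vanishes on vertical arrows, $c''$ has diameter at most $(2R+1)M$ on $\Delta$. Since $(c,\ell)$ is admissible, and hence light, the cardinality of $\Delta$ is bounded in terms of $R$.
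\end{proof}

\begin{lemma}\label{lem:sandwich}
There is a compact set $C_0\subseteq\wt G_K$ with $\wt Z\subseteq\Lambda(C_0)$. For every compact set $C\subseteq\wt G_K$ there is a finite set $F\subseteq N_0$ with $\Lambda(C)\subseteq\wt X_F$.
\end{lemma}

\begin{proof}
Consider the arrows of $(\wh K\times W_\square\times\cG_2)|_Z\times\{0\}\times\cG_\infty$ with $|t|\le1$ whose $\cG_2$- and $\cG_\infty$-coordinates are units or prefix the letter $0$. They form a compact subset of $\cG_K\times\cR_I\times\cG_\infty$. Let $C_0$ be its preimage under $\pi_0$. Starting from a point of $\wt Z$, we can translate by any element of a suitable orthant of $\Z^3$, and prefix $0$ any number of times in $\cG_2$ and in $\cG_\infty$. Lifting these arrows through $\pi_0$ gives an injective Lipschitz map from $\N^3\times\N\times\N$.

Now let $C$ be compact. It lies in the domain of some $\pi_n$, and $\pi_n(C)\subseteq C(D,F)^j\times C_1\times C_2$ for some $D$, $F$, $j$, a finite set $C_1\subseteq\cR_I$ and a compact set $C_2\subseteq\cG_\infty$. Then $\pi_n$ is an injective Lipschitz map
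\[
\Gamma(C,(x,i,\omega))\to\Gamma(C(D,F),x)\times\Gamma(C_1,i)\times\Gamma(C_2,\pi_n(\omega)).
\]
The second factor is finite, and the third has the light map $\ell$ to $\Z$. If $x\notin X_F$, then by Lemma~\ref{lem:light} the product has a light map to $\Z^4$. Lemma~\ref{lem:hex} shows that $(x,i,\omega)\notin\Lambda(C)$.
\end{proof}

\begin{proposition}\label{prop:recover}
Let $\Phi\colon\wt G_K\to\wt G_{K'}$ be an isomorphism, and mark objects belonging to $K'$ by a prime. Then $\Phi(\wt Z)\subseteq\wt X'_{F'}$ for some finite $F'$, and there is a homeomorphism $h\colon\wh K\to\wh K'$ with $\kappa'\circ\Phi=h\circ\kappa$ on $\wt Z$.
\end{proposition}

\begin{proof}
Put $C=C_0\cup\Phi^{-1}(C'_0)$. Then $\Phi(\Lambda(C))=\Lambda(\Phi(C))$. By Lemma~\ref{lem:sandwich},
\[
\wt Z\subseteq\Lambda(C)\subseteq\wt X_F,\qquad\wt Z'\subseteq\Lambda(\Phi(C))\subseteq\wt X'_{F'}
\]
for some finite $F$ and $F'$. By Lemma~\ref{lem:open}, $\kappa'\circ\Phi$ is continuous on $\Lambda(C)$, and it is constant on orbits.

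Take a point of $\wt Z$ with $\kappa=k$, and intersect its orbit with $\wt Z$. The closure of this set contains $\{k\}\times\{z_\infty\}\times Y_2\times\{0\}\times\wt\Omega$. This follows from the description of the orbits in $Z_\square$, minimality of $\cG_2$ and Theorem~\ref{thm:free}~(i). Hence $\kappa'\circ\Phi=h\circ\kappa$ on $\wt Z$ for a continuous map $h\colon\wh K\to\wh K'$. Every point of $\Lambda(C)$ lies in the orbit of a point of $\wt Z$, so this identity holds on $\Lambda(C)$. In the same way, $\kappa\circ\Phi^{-1}=h'\circ\kappa'$ on $\Lambda(\Phi(C))$ with $h'$ continuous. Since $\kappa$ and $\kappa'$ are surjective on these sets, $h'$ is inverse to $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
We have $C^*_r(W_K)=C^*_r(W_A)\oplus(C^*_r(\wh K\times W_\square)\otimes\cO_2)$. The second summand is nuclear and KK-equivalent to zero. Proposition~\ref{prop:G}~(iv) with trivial $\sigma$ gives $C^*_r(\cG_K)\cong A_0$. By Theorem~\ref{thm:free}, $\wt G_K$ is principal, $\dad(\wt G_K)\le6$ and $C^*_r(\wt G_K)\cong A\otimes\cO_\infty\cong A$. The unit space has the Cantor space $\wt\Omega$ as a factor. If $K$ is totally disconnected, then so are $\wh K$, $Y$ and $X$.

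A homeomorphism $K\to K'$ extends to $\wh K\to\wh K'$. It therefore induces an isomorphism $W_K\to W_{K'}$ preserving $Q$ and $c$, and hence an isomorphism $\wt G_K\to\wt G_{K'}$. The converse follows from Proposition~\ref{prop:recover}.
\end{proof}

\section{Twists}\label{s:twist}

In this section we fix one space $K$ and vary the twist. For $j\ge1$, glue the ordinal interval $[0,\omega^j]$ to a Cantor space by identifying its top point with a point $m_j$ of that Cantor space. Let $K$ be the compactification of the disjoint union of these spaces by one point $m_\infty$. Then $K$ is totally disconnected and $m_j\to m_\infty$. The closure of the set of scattered points of Cantor--Bendixson rank $r$ meets the perfect kernel of $K$ in $\{m_j:r<j\le\infty\}$. So every homeomorphism of $\wh K$ fixes all $m_j$.

Choose pairwise disjoint clopen neighbourhoods $U_j\subseteq\wh K\setminus\{m_\infty\}$ of the points $m_j$, $1\le j<\infty$. Define $f_j\in C(Y)$ by $f_j=\max(0,1-\xi_2/j)$ on $U_j\times Y_\square\times Y_2$, and $f_j=0$ elsewhere. The cocycles $\delta f_j$ have disjoint supports, on which $|\delta f_j|\le|t_2|/j$. So for every real sequence $\theta=(\theta_j)_{j\ge1}$,
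\[
a_\theta=\sum_j\sin(\theta_j)\,\delta f_j
\]
is a real-valued cocycle on $W_K$. Let $\tau$ be the second coordinate of $c$, which is $t_1$ on $\wh K\times W_\square\times\cG_2$. Extend $a_\theta$ and $\tau$ to $\cG_K$, and put
\[
\sigma_\theta(g,h)=\exp(ia_\theta(g)\tau(h)).
\]
We use the same symbol for the pullback to $\wt G_K$.

\begin{proposition}\label{prop:twist}
\begin{enumerate}
\item[(i)] $C^*_r(\wt G_K,\sigma_\theta)\cong A$ for all $\theta$.
\item[(ii)] If $\theta-\theta'\in c_0$, then $\sigma_\theta$ and $\sigma_{\theta'}$ are cohomologous.
\item[(iii)] Suppose that $\sigma_\theta\circ\Phi$ is cohomologous to $\sigma_{\theta'}$ for some automorphism $\Phi$ of $\wt G_K$. If $\sin\theta_j\to0$ along an infinite set $J$ of indices, then $\sin\theta'_j\to0$ along $J$.
\end{enumerate}
\end{proposition}

Note that, for any cocycle $\tau$ and continuous real function $f$ on the units,
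\begin{equation}\label{e:cob}
\exp(i\,\delta f(g)\tau(h))\quad\text{is the coboundary of}\quad g\mapsto\exp(-if(r(g))\tau(g)).
\end{equation}
For an infinite set $J$ of indices, put $M_J=\{m_j:j\in J\}\cup\{m_\infty\}$.

\begin{lemma}\label{lem:flux}
If $\sin\theta_j\to0$ along $J$, then $\sigma_\theta$ is a coboundary on the reduction of $\wt G_K$ to $\wt X_F\cap\kappa^{-1}(M_J)$, for every finite $F$. Conversely, if $\sigma_\theta$ is a coboundary on the reduction to $\wt Z\cap\kappa^{-1}(M_J)$, then $\sin\theta_j\to0$ along $J$.
\end{lemma}

\begin{proof}
If $\sin\theta_j\to0$ along $J$, then $f=\sum_{j\in J}\sin(\theta_j)f_j$ is continuous on $Y$, and $a_\theta=\delta f$ on the part of $W_K$ lying over $M_J$. The cocycle $a_\theta$ has a constant value $a_\theta(w)$ on the germs of $\lambda_w$. An arrow from $wz$ to $vz'$ is a germ of some $\lambda_v\alpha_U\lambda_w^{-1}$. So on the part of $X_F$ lying over $M_J$ we have $a_\theta=\delta\bar f$, where $\bar f(wz)=a_\theta(w)+f(z)$. This function is continuous by Lemma~\ref{lem:open}, and \eqref{e:cob} applies.

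For the converse, note that $\cG_K|_Z=W_K|_Z$ and that $c$ does not depend on the $\wh K$-coordinate. So the reduction in question is a product $M_J\times\cH$. Let $\sigma_\theta$ be the coboundary of $\beta$ there. Since $\sigma_\theta=1$ over $m_\infty$, the function $\beta(m_\infty,\cdot)$ is a homomorphism. Dividing by it, we may assume $\beta(m_\infty,\cdot)=1$. Then $\beta_j=\beta(m_j,\cdot)$ tends to $1$ along $J$, uniformly on compact subsets of $\cH$.

Fix a unit of $\cH$ over the point of $Z_\square$ with $\xi_2=0$ and all other coordinates $\infty$. For $p\in\N^2$, let $\gamma_p\in\cH$ be the arrow starting at this unit which lifts, through $\pi_0$, the translation by $(p_1,p_2,0)$, with units in all other coordinates. Let $e_1,e_2$ be the standard basis of $\Z^2$. The arrows $h_p=\gamma_{p+e_1}\gamma_p^{-1}$ and $v_p=\gamma_{p+e_2}\gamma_p^{-1}$ all lie in one compact set. So the principal arguments of $\beta_j(h_p)$ and $\beta_j(v_p)$ are bounded by numbers $\varepsilon_j$ which tend to $0$ along $J$.

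We have $v_{p+e_1}h_p=h_{p+e_2}v_p$. Over $m_j$, and for $p_2<j$, we have $\sigma_\theta(v_{p+e_1},h_p)=\exp(-i\sin(\theta_j)/j)$ and $\sigma_\theta(h_{p+e_2},v_p)=1$. As soon as $\varepsilon_j<1$, this gives the equality of real numbers
\[
\arg\beta_j(h_p)+\arg\beta_j(v_{p+e_1})-\arg\beta_j(h_{p+e_2})-\arg\beta_j(v_p)=-\sin(\theta_j)/j.
\]
Sum over $0\le p_1<n$ and $0\le p_2<j$. The interior terms cancel, so $n|\sin\theta_j|\le(2n+2j)\varepsilon_j$. Letting $n\to\infty$ yields $|\sin\theta_j|\le2\varepsilon_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:twist}]
(i) The $2$-cocycle $\sigma_\theta$ is trivial on $W_A$, and on the rest of $W_K$ it is pulled back from $\wh K\times W_\square$. Hence
\[
C^*_r(W_K,\sigma_\theta)=C^*_r(W_A)\oplus(C^*_r(\wh K\times W_\square,\sigma_\theta)\otimes\cO_2).
\]
Twisted C*-algebras of amenable groupoids are nuclear \cite{Tak}. So the second summand is nuclear and KK-equivalent to zero. Now apply Proposition~\ref{prop:G}~(iv) and Theorem~\ref{thm:free}~(iii).

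(ii) The function $f=\sum_j(\sin\theta_j-\sin\theta'_j)f_j$ is continuous, and $a_\theta-a_{\theta'}=\delta(f\circ\rho)$ on horizontal arrows. By \eqref{e:cob} and Proposition~\ref{prop:G}~(ii), $\sigma_\theta\overline{\sigma_{\theta'}}$ is a coboundary on $\cG_K$, hence on $\wt G_K$.

(iii) The homeomorphism of Proposition~\ref{prop:recover} fixes $M_J$ pointwise. So $\Phi$ maps $\wt Z\cap\kappa^{-1}(M_J)$ into $\wt X_F\cap\kappa^{-1}(M_J)$ for some finite $F$. By the first half of Lemma~\ref{lem:flux}, $\sigma_\theta\circ\Phi$ is a coboundary on the reduction to $\wt Z\cap\kappa^{-1}(M_J)$. The same then holds for $\sigma_{\theta'}$, and the second half of the lemma applies.
\end{proof}

\section{Families of C*-diagonals in UCT Kirchberg algebras, and their complexity}

\begin{theorem}\label{thm:main}
Let $A$ be a UCT Kirchberg algebra. There is a Borel map $K\mapsto B_K$ from the non-empty compact subsets of $\Hc$ to the C*-diagonals of $A$ with the following properties.
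\begin{enumerate}
\item[(i)] $(A,B_K)\cong(A,B_{K'})$ if and only if $K$ and $K'$ are homeomorphic.
\item[(ii)] $B_K$ comes from an untwisted principal groupoid of dynamic asymptotic dimension at most $6$.
\item[(iii)] If $K$ is totally disconnected, then $B_K$ has Cantor spectrum.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:turb}
Let $A$ be a UCT Kirchberg algebra. Conjugacy of C*-diagonals of $A$ with Cantor spectrum is not Borel reducible to isomorphism of countable structures. This remains true for the diagonals whose Weyl groupoid is one fixed groupoid, of dynamic asymptotic dimension at most $6$.
\end{theorem}

It only remains to transport our two families into $A$ in a Borel way.

\begin{lemma}\label{lem:transport}
Let $t$ be either the parameter $K$ of Section~\ref{s:K} or the parameter $\theta$ of Section~\ref{s:twist}. Let $A_t$ be $C^*_r(\wt G_K)$ or $C^*_r(\wt G_K,\sigma_\theta)$, respectively. There are isomorphisms $A_t\cong A$ such that the image $B_t$ of the canonical diagonal is a Borel function of $t$.
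\end{lemma}

\begin{proof}
We check the hypothesis of Lemma~\ref{lem:borel}. Identify the isolated points of $\wh K$ with their indices $j$. Then the alphabet $N$ does not depend on $t$. Neither does the source fibre of $\cG_K$ at a fixed infinite word, because its arrows are germs of maps $\lambda_v\lambda_w^{-1}$ and are determined by range and length. The regular representation on this fibre realizes the simple algebras $D_t=C^*_r(\cG_K)$, respectively $D_t=C^*_r(\cG_K,\sigma_\theta)$, faithfully on a fixed Hilbert space.

The algebra $D_t$ is generated by the $S_n$ and countably many $c$-homogeneous functions in $C_c(W_K)$. We choose each of them to be either a fixed function on $W_A$, or $f|_{\wh K}\otimes f'$ with fixed $f\in C(\Hc\times[0,1])$ and $f'\in C_c(W_\square\times\cG_2)$. We include generators of $C(Y)$ among them. All matrix entries of these operators are Borel in $t$: they are constants, possibly multiplied by some $f(k_j,2^{-j})$ or by values of $\sigma_\theta$.

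Now $A_t$ is the limit of the algebras $D_t\otimes C^*(\cR_I)\otimes\cO_\infty$ under injective connecting maps. At each stage take all tensors $a\otimes e\otimes a'$, where $a$ is a word in the above generators and their adjoints, $e$ is a matrix unit, and $a'$ runs through a fixed countable dense subset of $\cO_\infty$ containing a dense subset of $C(\Omega)$. These elements generate $A_t$, and a subfamily with a fixed index set generates its diagonal. By \eqref{e:phi}, a connecting map sends $a\otimes e\otimes a'$ to $a\otimes e\otimes a''$, where $a''$ depends only on the stage, on $a'$ and on the $(c,\ell)$-degree of $a$. So any polynomial in these elements is represented, at a sufficiently late stage, by an operator on a fixed Hilbert space with Borel matrix entries. Its norm is therefore Borel in $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Theorem~\ref{thm:rigid}, Lemma~\ref{lem:transport} and the Kumjian--Renault correspondence.
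\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:turb}]
The diagonals $B_\theta$ of Lemma~\ref{lem:transport} have Cantor spectrum and a common Weyl groupoid. By Proposition~\ref{prop:twist}~(ii), $B_\theta$ and $B_{\theta'}$ are conjugate if $\theta-\theta'\in c_0$. Suppose that there were a Borel reduction to isomorphism of countable structures. By turbulence, there would be a comeagre set $\Theta$ of sequences such that all $B_\theta$, $\theta\in\Theta$, are conjugate.

The condition $\liminf_j|\sin\theta_j|=0$ is comeagre. So we can choose $\theta\in\Theta$ and an infinite set $J$ along which $\sin\theta_j\to0$. By Proposition~\ref{prop:twist}~(iii), $\sin\theta'_j\to0$ along $J$ for all $\theta'\in\Theta$. This is a meagre condition on $\theta'$, a contradiction.
\end{proof}

Together with the results of \cite{Zie} and \cite{CG} recalled in Section~2, the two theorems give the following.

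\begin{corollary}\label{cor:main}
Let $A$ be a UCT Kirchberg algebra.
\begin{enumerate}
\item[(i)] Conjugacy of Cartan subalgebras of $A$ and conjugacy of C*-diagonals of $A$ are both Borel bireducible with the complete orbit equivalence relation.
\item[(ii)] Isomorphism of countable structures is Borel reducible to conjugacy of C*-diagonals of $A$ with Cantor spectrum, even of untwisted ones. Conjugacy of all C*-diagonals of $A$ with Cantor spectrum is not Borel reducible to isomorphism of countable structures.
\end{enumerate}
\end{corollary}

\end{document}
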